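\documentclass[11pt]{amsart}

\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Cu}{\mathrm{Cu}}
\newcommand{\Cusim}{\mathrm{Cu}^\sim}
\newcommand{\ov}[1]{\overline{#1}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\sr}{sr}
\DeclareMathOperator{\rc}{rc}

\title{Stable rank and cancellation in simple C*-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

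\begin{document}

\begin{abstract}
We prove that a simple C*-algebra with almost stable rank one has stable rank one, which answers a question recorded by Fu and Lin. The same conclusion holds for a simple C*-algebra whose Cuntz semigroup has weak cancellation. More generally, we compute the stable rank of an arbitrary simple unital C*-algebra from the map of its Cuntz semigroup into the augmented Cuntz semigroup of Robert and Santiago. The stable rank of such an algebra is therefore determined by its Cuntz semigroup and the class of the unit. In the stably finite case it is at most $\lceil r\rceil+1$, where $r$ is the radius of comparison.
\end{abstract}

\maketitle

\section{Introduction}
Much of the use of the Cuntz semigroup in classification theory depends on stable rank one. This hypothesis yields weak cancellation \cite{RW}, it turns Cuntz equivalence into isomorphism of Hilbert modules \cite{CEI}, and it is what the classification of homomorphisms in \cite{RobertNCCW} requires of the codomain. It can be hard to verify, especially in the absence of projections. For this reason Robert \cite{RobertZ} introduced a substitute. A C*-algebra has \emph{almost stable rank one} if each of its hereditary subalgebras $D$ lies in the closure of the invertible elements of the unitization of $D$. This condition has since been widely used for stably projectionless C*-algebras.

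It has remained open whether, for simple C*-algebras, the substitute is any weaker than stable rank one; see the introduction of \cite{FuLin}. Robert and Santiago showed that it forces the stable rank to be at most two \cite[proof of Theorem 6.13]{RS}. Stable rank one was then obtained by Fu, Li, and Lin for finite simple $\mathcal Z$-stable algebras \cite{FLL}. Fu and Lin answered the question for separable simple algebras with strict comparison in which all ranks occur \cite{FuLin}, and Lin showed that finiteness can replace almost stable rank one in their theorem \cite{Lin}. Recent related work includes \cite{Fu} and \cite{Thiel}. These partial answers all pass through comparison by quasitraces. Without such comparison, a simple stably finite C*-algebra can have any stable rank \cite{Villadsen}, and cancellation of projections does not imply stable rank one \cite{TomsCanc}.

Here we answer the question in general. Let $A$ be a simple C*-algebra, and let $x\mapsto\ov x$ be the natural map from its Cuntz semigroup $\Cu(A)$ to the augmented Cuntz semigroup $\Cusim(A)$ of \cite{RS}. We prove the following.
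\begin{enumerate}
\item
Stable rank one of $A$ is equivalent to almost stable rank one, to weak cancellation in $\Cu(A)$, to injectivity of $x\mapsto\ov x$, and to the existence of a common bound on the stable ranks of the hereditary subalgebras of $A$ (Theorem \ref{rankone}).
\item
If $A$ is unital, then its stable rank is the least $m\geq1$ such that
\[
\ov x+(m-1)\ov{[1]}\leq\ov y\quad\Longrightarrow\quad x\leq y
\]
for all $x,y\in\Cu(A)$ (Theorem \ref{formula}).
\item
If $A$ is unital and stably finite, then $\sr(A)\leq\lceil\rc(A)\rceil+1$ (Corollary \ref{radius}).
\end{enumerate}
We assume no separability, nuclearity, divisibility, or strict comparison. Simplicity is needed for the results on cancellation (Example \ref{square}).

The idea that we take from \cite{RS} is to compare Cuntz classes as formal differences, adding to each approximant as many copies of the unit as it needs. The resulting semigroup always has weak cancellation. Thus a hypothesis that concerns only the unit, such as the one in (2), allows us to cancel arbitrarily small, non-compact elements. We use this to control the cokernels of operators defined on a small Hilbert module $H$. Up to a small perturbation, any column $T$ becomes a limit of left invertible operators once we add to it the zero operator on enough copies of $H$. We remove all but a fixed number of these copies by a matrix elimination like that in \cite[Theorem 4.8]{RS}, which goes back to Bass and to Warfield \cite{Warfield}. The remaining copies are small enough to be moved inside the approximate kernel of $T$. Two older ideas also enter. Cancelling small summands one at a time is how Rieffel and Blackadar proved cancellation of projections in simple C*-algebras that have small corners of bounded stable rank \cite{RieffelCanc, Blackadar}. The use of simplicity to join a kernel to a cokernel comes from R{\o}rdam \cite{RordamUHF}.

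Section \ref{prelims} collects what we need on Cuntz semigroups and stable rank. In Section \ref{zero} we add and remove zero summands, and arrive at a criterion for bounding the stable rank of a simple C*-algebra. In Section \ref{cancellation} we relate this criterion, and the stable rank itself, to the order in $\Cusim(A)$. The results listed above are proved in Section \ref{simple}.

\section{Preliminaries}\label{prelims}
Let $A$ be a nonzero C*-algebra. Throughout the paper $B$ denotes its minimal unitization, so that $B=A$ if $A$ is unital. Hereditary subalgebras are always closed.

\subsection{The Cuntz semigroup}
We write $[a]\in\Cu(A)$ for the Cuntz class of $a\in(A\otimes\K)_+$ and $\ll$ for compact containment; see \cite{APT, CEI}. We view $\Cu(A)$ as an ideal of $\Cu(B)$. Recall that $[z^*z]=[zz^*]$, and that $a\leq b+c$ implies $[a]\leq[b]+[c]$ for positive $a,b,c$.

Let $f\geq0$ be a continuous function that vanishes near $0$. Then $[f(a)]\ll[a]$, and $[a]$ is the supremum of these classes. By R{\o}rdam's lemma, if $[a]\leq[c]$, then there is $v$ such that
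\begin{equation}\label{rordam}
v^*v=f(a)\quad\text{and}\quad v\in\ov{c(A\otimes\K)}.
\end{equation}

A Cu-semigroup has \emph{weak cancellation} if $x+z\ll y+z$ implies $x\leq y$. Applying this to all $x'\ll x$, we get the form that we shall use:
\begin{equation}\label{wc}
x+z\leq y+z'\ \text{ and }\ z'\ll z\quad\Longrightarrow\quad x\leq y.
\end{equation}
The Cuntz semigroup of a C*-algebra of stable rank one has this property \cite[Theorem 4.3]{RW}.

\subsection{The augmented Cuntz semigroup}
The elements of $\Cusim(A)$ are formal differences of a Cuntz class and a multiple of the unit. We only need the following facts about it.
\begin{description}
\item[A1]
The map $x\mapsto\ov x$ from $\Cu(A)$ to $\Cusim(A)$ preserves addition, order, and $\ll$. Moreover, $\ov x\leq\ov y$ if and only if for each $x'\ll x$ there is $n\in\N$ with $x'+n[1]\leq y+n[1]$ in $\Cu(B)$. If $A$ is unital, then $\ov{[1]}$ has an additive inverse. See \cite[Section 3 and Proposition 4.1]{RS}.
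\item[A2]
$\Cusim(A)$ is a Cu-semigroup, not necessarily positively ordered, with weak cancellation \cite[Theorem 4.4 and Corollary 4.6]{RS}.
\item[A3]
If $\ov x\leq\ov y$ and $x'\ll x$, then there is $z\in\Cu(A)$ with $x'\leq z$ and $\ov z=\ov y$. This is \cite[Lemma 3.3]{RS}; the element $z$ given there has rank zero, and so belongs to $\Cu(A)$. In particular, if $x\mapsto\ov x$ is injective, then it is an order embedding.
\end{description}

\subsection{Stable rank}
We treat the elements of $B^m$ as columns, that is, as operators $B\to B^m$. The stable rank $\sr(A)$ is the least $m\geq1$ for which the left invertible columns are dense in $B^m$, and is $\infty$ if there is no such $m$ \cite{Rieffel}. Density then also holds in $B^k$ for all $k\geq m$. Stable rank one passes to hereditary subalgebras, and elementary C*-algebras have stable rank one. Two further results of Robert and Santiago will be used.
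\begin{description}
\item[S1]
If $A$ is unital, $\sr(A)\leq m$, and $x+(m+1)[1]\leq y+[1]$ in $\Cu(A)$, then $x+m[1]\leq y$ \cite[Theorem 4.9]{RS}.
\item[S2]
If $A$ lies in the closure of the invertible elements of its unitization, then $\sr(A)\leq2$ \cite[proof of Theorem 6.13]{RS}. Indeed, a scalar unitary matrix moves any column in $B^2$ to a column with one entry in $A$.
\end{description}

\section{Zero summands}\label{zero}
In this section $A$ is simple.

\subsection{Admissible operators}
Fix a nonzero hereditary subalgebra $D\subseteq A$, and consider the Hilbert $B$-module $H=\ov{DB}$. The spaces of compact operators $H\to H$, $B\to H$, $H\to B$, and $B\to B$ are $D$, $\ov{DB}$, $\ov{BD}$, and $B$, acting by left multiplication. Below, $E$ and $F$ stand for modules of the form $B^k\oplus H^n$.

Let us call an operator $E\to F$ \emph{admissible} if it is the sum of a compact operator and a scalar matrix acting between the copies of $H$. Admissible operators are closed under sums, products, adjoints, and norm limits. Those on $E$ form a unital C*-algebra, which for $E=H$ is the minimal unitization of $D$. \emph{All operators between such modules are assumed to be admissible.} An operator $T$ is left invertible exactly when $T^*T$ is invertible. This is an open condition, and the left inverse can be chosen admissible. Row and column operations show that
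\begin{equation}\label{schur}
\begin{pmatrix}X&Y\\Z&1\end{pmatrix}\text{ is left invertible}\quad\Longleftrightarrow\quad X-YZ\text{ is left invertible}.
\end{equation}

Given $T\colon E\to F$, we denote by $\alpha(T)$ its distance to the left invertible operators $E\to F$. We denote the zero operator on $H^n$ by $0_n$.

The first lemma is a form of the argument of Herman and Vaserstein \cite{HV}. It lets us perform eliminations without keeping track of norms.

\begin{lemma}\label{criterion}
Let $T\colon E\to F$, let $\epsilon>0$, and set $b=(\epsilon-|T|)_+$.
\begin{enumerate}[(i)]
\item
If $\alpha(T)=0$, then $T+Rb$ is left invertible for some $R\colon E\to F$.
\item
If $Q$ is a contraction on $F$ and $QT+Rb$ is left invertible for some $R$, then $\alpha(QT)\leq\epsilon$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The operator $c=T^*T+b$ is invertible. Set $L=c^{-1}T^*$, so that $LT=1-c^{-1}b$. Choose $\Delta$ such that $T+\Delta$ is left invertible and $\|\Delta L\|<1$. Since $T+\Delta=(1+\Delta L)T+\Delta c^{-1}b$, we can take $R=(1+\Delta L)^{-1}\Delta c^{-1}$.

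(ii) For $k\geq1$ the operator $(QT+Rb)(1+kb)^{-1}$ is left invertible. By functional calculus,
\[
\|T-T(1+kb)^{-1}\|\leq\epsilon\quad\text{and}\quad\|b(1+kb)^{-1}\|\leq 1/k.
\]
Hence $\alpha(QT)\leq\epsilon+\|R\|/k$ for all $k$.
\end{proof}

\begin{lemma}\label{many}
Let $m\geq1$. For a dense set of $T\in B^m$, we have $\alpha(T\oplus0_k)=0$ for all sufficiently large $k$.
\end{lemma}
\begin{proof}
As $A$ is simple, the span of $BD\cdot DB$ is dense in $A$. Thus the columns $T=\lambda+xy$ are dense in $B^m$, where $\lambda\in\C^m$ is nonzero and $y\colon B\to H^k$ and $x\colon H^k\to B^m$ are compact. Here $k$ can be increased at will by adding zero entries. For such $T$ and $\epsilon>0$, the operator
\[
\begin{pmatrix}T&\epsilon x\\ \epsilon y&\epsilon^2\end{pmatrix}
=\begin{pmatrix}1&0\\0&\epsilon\end{pmatrix}
\begin{pmatrix}T&x\\y&1\end{pmatrix}
\begin{pmatrix}1&0\\0&\epsilon\end{pmatrix}
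\]
is left invertible by \eqref{schur}. It tends to $T\oplus0_k$ as $\epsilon\to0$.
\end{proof}

\subsection{Removing one summand}
Let us say that $T\colon E\to F$ \emph{leaves room for $H$} if for every $s\colon H\to F$ and $\delta>0$ there are a contraction $Q$ on $F$ and operators $s'\colon H\to F$ and $\rho\colon F\to H$ such that
\begin{equation}\label{room}
\|QT-T\|<\delta,\qquad\|s'-s\|<\delta,\qquad\rho QT=0,\qquad\rho s'=1.
\end{equation}

\begin{lemma}\label{removeone}
If $T$ leaves room for $H$ and $\alpha(T\oplus0_1)=0$, then $\alpha(T)=0$.
\end{lemma}
\begin{proof}
Let $\epsilon>0$ and $b=(\epsilon-|T|)_+$. Lemma \ref{criterion} (i), applied to $T\oplus0_1$, gives a left invertible operator of the form
\[
\begin{pmatrix}T+R_1b&s\\R_2b&t\end{pmatrix}\colon E\oplus H\to F\oplus H.
\]
Choose $Q,s',\rho$ as in \eqref{room}, with $\delta<\epsilon$ so small that this matrix stays left invertible when $T$ and $s$ are replaced by $QT$ and $s'$. We have
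\[
\begin{pmatrix}1&0\\(1-t)\rho&1\end{pmatrix}
\begin{pmatrix}QT+R_1b&s'\\R_2b&t\end{pmatrix}
=\begin{pmatrix}QT+R_1b&s'\\R_3b&1\end{pmatrix},
\]
where $R_3=(1-t)\rho R_1+R_2$. By \eqref{schur}, $QT+(R_1-s'R_3)b$ is left invertible. Lemma \ref{criterion} (ii) now gives $\alpha(QT)\leq\epsilon$, and so $\alpha(T)\leq2\epsilon$.
\end{proof}

Let $m,n\geq1$. We say that $D$ has \emph{property $R(m,n)$} if $T\oplus0_k$ leaves room for $H$ for all $T\in B^m$ and all $k\geq n$.

\begin{lemma}\label{srroom}
If $\sr(D)\leq n$, then $D$ has property $R(m,n)$ for every $m$.
\end{lemma}
\begin{proof}
Let $k\geq n$, and write $s\colon H\to B^m\oplus H^k$ as a column $(s_0,s_1)$. Then $s_1$ is a column of length $k$ over the minimal unitization of $D$. Approximate it by a column $s_1'$ with a left inverse $\rho_1$, and take $Q=1$, $s'=(s_0,s_1')$, and $\rho=(0\ \ \rho_1)$.
\end{proof}

\begin{proposition}\label{few}
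If $D$ has property $R(m,n)$, then $\alpha(T\oplus0_n)=0$ for all $T\in B^m$.
\end{proposition}
\begin{proof}
For $T$ in the dense set of Lemma \ref{many}, this follows from Lemma \ref{removeone} by downward induction on $k$. The general case follows because $\alpha$ is continuous.
\end{proof}

\subsection{Removing the last summands}
We now let $D$ vary. It is essential in the next theorem that $n$ does not depend on $D$.

\begin{theorem}\label{engine}
Let $A$ be a simple C*-algebra whose minimal unitization $B$ is finite, and let $m,n\geq1$. Suppose that every nonzero hereditary subalgebra of $A$ contains a nonzero hereditary subalgebra with property $R(m,n)$. Then $\sr(A)\leq m$.
\end{theorem}
\begin{proof}
We may assume that $A$ is not elementary. Let $T\in B^m$ be a column that is not left invertible, and let $\epsilon>0$. We will move $T$ by at most $2\epsilon$ and then show that $\alpha(T)\leq\epsilon$.

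Let us first arrange that the spectrum of $|T|$ meets $(0,\epsilon)$. If it does not, then $T$ has closed range. Let $p\in B$ and $q\in M_m(B)$ be the projections onto the kernels of $T$ and $T^*$. Then $p\neq0$, and $1-p$ is equivalent to $1_m-q$. Since $B$ is finite, $q\neq0$. As $A$ is a simple essential ideal of $B$, there is $z\in qA^mp$ of norm $\epsilon/2$. Then $|T+z|$ is the orthogonal sum of $|T|$ and $|z|$, and we replace $T$ by $T+z$.

Let $\gamma\in(0,\epsilon)$ belong to the spectrum of $|T|$. Choose a continuous function $g\geq0$ such that $tg(t)=\gamma$ near $\gamma$ and $|tg(t)-t|\leq\epsilon$ for all $t\geq0$. After replacing $T$ by $Tg(|T|)$, the hereditary subalgebra
\[
C=\{a\in A:|T|a=a|T|=\gamma a\}
\]
is nonzero. Here we use again that $A$ is essential in $B$.

The algebra $C$ is simple and not elementary. By Glimm's lemma, it receives a nonzero homomorphism from $C_0((0,1],M_n)$. Hence there are $u_1,\ldots,u_n\in C$ and a nonzero $h\in C_+$ with $u_i^*u_j=\delta_{ij}h$. Choose a nonzero hereditary subalgebra $D\subseteq\ov{hAh}$ with property $R(m,n)$, and let $H=\ov{DB}$.

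Set $b=(\gamma-|T|)_+$. By Proposition \ref{few} and Lemma \ref{criterion} (i), there is a left invertible operator
\[
S=\begin{pmatrix}T+R_1b&s\\R_2b&t\end{pmatrix}\colon B\oplus H^n\to B^m\oplus H^n.
\]
We may assume that $t=1+k$ with $k$ compact. This is automatic if $D$ is unital. Otherwise, passing to the quotient by the compact operators shows that the scalar part of $t$ is invertible, and we multiply the second column by its inverse. Since $s$ and $k$ are compact, after a small perturbation of these two operators there is $d\in D_+$ such that
\[
se=s\quad\text{and}\quad ke=k,\qquad\text{where }e=d\otimes1_n.
\]

Write $u_i=v_ih^{1/2}$ for the polar decomposition in $A^{**}$. The elements $v_id^{1/2}$ belong to $C\cap\ov{BD}$. So the row $u=(v_1d^{1/2},\ldots,v_nd^{1/2})$ is a compact operator $H^n\to B$, with
\[
u^*u=e,\qquad|T|u=\gamma u,\qquad bu=0.
\]
Set $v=\gamma^{-2}u^*T^*$, so that $vT=u^*$. Fix a real number $\lambda>\|vs\|$, and set
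\[
s'=s+\lambda Tu,\qquad\rho=-k(vs+\lambda)^{-1}v.
\]
Then $vs'=(vs+\lambda)e$, whence $\rho s'=-k$. It follows that
\[
\begin{pmatrix}1&0\\\rho&1\end{pmatrix}S\begin{pmatrix}1&\lambda u\\0&1\end{pmatrix}
=\begin{pmatrix}T+R_1b&s'\\(R_2+\rho R_1)b-k(vs+\lambda)^{-1}u^*&1\end{pmatrix}.
\]
By \eqref{schur}, some column of the form $T+R_3b+R_4u^*$ is left invertible.

Finally, let $b'=(\epsilon-|T|)_+$. Since $\gamma<\epsilon$, we have $b\in Bb'$ and $u^*=(\epsilon-\gamma)^{-1}u^*b'$. Thus $T+Rb'$ is left invertible for some $R\in B^m$. By Lemma \ref{criterion} (ii), $\alpha(T)\leq\epsilon$.
\end{proof}

\section{Cancellation in the augmented Cuntz semigroup}\label{cancellation}

\subsection{Bounds for unital C*-algebras}
Let $A$ be unital, not necessarily simple. We denote by $\kappa(A)$ the least $m\geq1$ such that
\begin{equation}\label{kappa}
\ov x+(m-1)\ov{[1]}\leq\ov y\quad\Longrightarrow\quad x\leq y
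\end{equation}
for all $x,y\in\Cu(A)$, and we set $\kappa(A)=\infty$ if there is none. Clearly \eqref{kappa} then holds for all $m\geq\kappa(A)$. By A1, the number $\kappa(A)$ depends only on the ordered semigroup $\Cu(A)$ and the element $[1]$.

We will measure approximate cokernels as follows.

\begin{lemma}\label{cokernel}
Let $A$ be any C*-algebra. Let $a,b\in M_k(A)_+$ with $\|a\|\leq1$, let $\delta>0$, and set $c=(a-\delta^{-2}b)_+$. Then $[a]\leq[c]+[b]$. Moreover, $\|v^*bv\|\leq\delta^2$ for every contraction $v\in\ov{cA^k}$.
\end{lemma}
\begin{proof}
The first claim follows from $a\leq c+\delta^{-2}b$. The negative part of $a-\delta^{-2}b$ annihilates $v$, so $v^*(a-\delta^{-2}b)v\geq0$. This gives the second claim.
\end{proof}

\begin{theorem}\label{bounds}
If $A$ is a unital C*-algebra, then $\kappa(A)\leq\sr(A)\leq\kappa(A)+1$.
\end{theorem}
\begin{proof}
Suppose that $\sr(A)\leq m$ and $\ov x+(m-1)\ov{[1]}\leq\ov y$. Let $[a]\ll x$, and write $y=[c]$. By A1,
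\[
[a]+(m-1+n)[1]\leq[c]+n[1]
\]
for some $n\geq1$. By S1, we can lower $n$ by one whenever $n\geq2$. Hence $[a]+m[1]\leq[c]+[1]$.

Let $f\geq0$ be continuous, with $f=0$ near $0$ and $f(1)=1$. By \eqref{rordam} there is a compact operator
\[
z=\begin{pmatrix}z_{11}&z_{12}\\z_{21}&r\end{pmatrix}\colon\ell^2(A)\oplus A^m\to\ell^2(A)\oplus A
\]
such that $z^*z=f(a)\oplus1_m$ and the ranges of $z_{11}$ and $z_{12}$ lie in $\ov{c\,\ell^2(A)}$. Since $\sr(A)\leq m$, there is a row $r'$ with $\|r'-r\|\leq1$ that has a right inverse $\sigma$. Set $t=\sigma z_{21}$ and $u=z_{11}-z_{12}t$. Then
\[
z\begin{pmatrix}1\\-t\end{pmatrix}=\begin{pmatrix}u\\(r'-r)t\end{pmatrix}.
\]
Multiplying each side on the left by its adjoint, we obtain $f(a)+t^*t\leq u^*u+t^*t$. Thus $[f(a)]\leq[uu^*]\leq[c]$. Since $f$ and $[a]\ll x$ were arbitrary, $x\leq y$. This proves the first inequality.

Suppose now that $\kappa(A)\leq m$. Let $T\in A^{m+1}$ and $\delta>0$, and apply Lemma \ref{cokernel} with $a=1_{m+1}$ and $b=TT^*$. We get $(m+1)[1]\leq[c]+[1]$, and so $\ov{[1]}+(m-1)\ov{[1]}\leq\ov{[c]}$. By \eqref{kappa}, $[1]\leq[c]$. Hence there is $w\in\ov{cA^{m+1}}$ with $w^*w=1$, and $\|w^*T\|\leq\delta$. Then $w^*(T+2\delta w)$ is invertible, so $T+2\delta w$ is left invertible. Thus $\sr(A)\leq m+1$.
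\end{proof}

\begin{example}\label{square}
Let $A=C([0,1]^2)$. By \cite{RobertDim}, the rank identifies $\Cu(A)$ with the lower semicontinuous functions $[0,1]^2\to\N\cup\{\infty\}$. So $\kappa(A)=1$, and $\Cu(A)$ has weak cancellation. Also, all hereditary subalgebras of $A$ have stable rank at most two. However, $\sr(A)=2$.
\end{example}

\subsection{Room from cancellation}
The extra $1$ in Theorem \ref{bounds} comes from placing a whole copy of the unit in the cokernel. We now place only a copy of $H$ there. In the next lemma $m=0$ is allowed; in that case $T$ is the empty column and $[T^*T]=0$.

\begin{lemma}\label{cancelroom}
Let $A$ be simple, and suppose that either $A$ is unital or $m=0$. Let $T\in A^m$. Assume that for all $x',x,y\in\Cu(A)$ with $x'\ll x$,
\begin{equation}\label{hyp}
m[1]+3x\leq y+[T^*T]+x'\quad\Longrightarrow\quad x\leq y.
\end{equation}
Let $D\subseteq A$ be a nonzero hereditary subalgebra and let $H=\ov{DB}$. Then $T\oplus0_k$ leaves room for $H$ for all $k\geq5$.
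\end{lemma}
\begin{proof}
Let $s\colon H\to B^m\oplus H^k$. It suffices to find, for each $\delta>0$, an isometry $w\colon H\to B^m\oplus H^k$ such that
\begin{equation}\label{almostperp}
\|w^*(T\oplus0_k)\|\leq\delta\quad\text{and}\quad\|w^*s\|\leq\delta.
\end{equation}
Indeed, $Q=1-ww^*$, $s'=Qs+\delta w$, and $\rho=\delta^{-1}w^*$ then satisfy \eqref{room} with $3\delta$ in place of $\delta$. It is also enough to do this for a dense set of operators $s$.

Write $s$ as a column $(s_0,s_1,\ldots,s_k)$, where $s_0\colon H\to B^m$ and the other entries act on $H$. Left multiplication by a scalar unitary on $H^k$ does not change $T\oplus0_k$. Since $k\geq5$, we may therefore assume that $s_1,\ldots,s_4\in D$. After a small perturbation, there are a contraction $d\in D_+$ and a continuous $f\colon[0,1]\to[0,1]$ vanishing near $0$ such that $e=f(d)$ satisfies
\[
s_ie=s_i\quad(0\leq i\leq3),\qquad es_4=s_4.
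\]

Consider the columns $t=(T,0,0,0)$ and $r=(s_0,s_1,s_2,s_3)$ in $A^{m+3}$. Apply Lemma \ref{cokernel} to
\[
a=1_m\oplus d\oplus d\oplus d\quad\text{and}\quad b=tt^*+rr^*.
\]
Both elements belong to the hereditary subalgebra of $M_{m+3}(A)$ formed by the compact operators on $B^m\oplus H^3$. Hence so does $c$. Since $re=r$, we get
\[
m[1]+3[d]\leq[c]+[T^*T]+[e].
\]
As $[e]\ll[d]$, \eqref{hyp} gives $[d]\leq[c]$. By \eqref{rordam} there is a column $v\in\ov{cA^{m+3}}$ with $v^*v=e$. It is a compact operator $H\to B^m\oplus H^3$, and Lemma \ref{cokernel} shows that $\|v^*t\|\leq\delta$ and $\|v^*r\|\leq\delta$.

Define $w$ to be the column
\[
w=\big(v,\,(1-e)^{1/2},\,0\big)\colon H\to(B^m\oplus H^3)\oplus H\oplus H^{k-4}.
\]
It is admissible, and $w^*w=1$. The only nonzero entry of $w^*(T\oplus0_k)$ is $v^*t$. Since $(1-e)^{1/2}s_4=0$, we also have $w^*s=v^*r$. This proves \eqref{almostperp}.
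\end{proof}

\section{Simple C*-algebras}\label{simple}

\subsection{Stable rank one}

\begin{theorem}\label{rankone}
For a simple C*-algebra $A$, the following are equivalent:
\begin{enumerate}[(i)]
\item
$A$ has stable rank one.
\item
$A$ has almost stable rank one.
\item
$\Cu(A)$ has weak cancellation.
\item
The map $x\mapsto\ov x$ from $\Cu(A)$ to $\Cusim(A)$ is injective.
\item
There is $n\in\N$ such that $\sr(D)\leq n$ for all hereditary subalgebras $D\subseteq A$.
\end{enumerate}
\end{theorem}
\begin{proof}
(i)$\Rightarrow$(ii) holds because stable rank one passes to hereditary subalgebras, and (ii)$\Rightarrow$(v) holds with $n=2$ by S2.

(i)$\Rightarrow$(iv). The algebra $B$ has stable rank one, so $\Cu(B)$ has weak cancellation. By \eqref{wc}, the compact element $n[1]$ in A1 can be cancelled.

(iv)$\Rightarrow$(iii). By A3, $x\mapsto\ov x$ is an order embedding. It preserves addition and $\ll$, and $\Cusim(A)$ has weak cancellation by A2. Hence so does $\Cu(A)$.

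(iii)$\Rightarrow$(v). By \eqref{wc}, condition \eqref{hyp} holds with $m=0$. Let $D\neq0$ be hereditary. Lemma \ref{cancelroom} says in particular that every $s\colon H\to H^5$ is a limit of left invertible operators. That is, $\sr(D)\leq5$.

(v)$\Rightarrow$(i). By Lemma \ref{srroom}, every nonzero hereditary subalgebra has property $R(1,n)$. In view of Theorem \ref{engine}, we need only show that $B$ is finite.

Suppose that $v\in B$ is an isometry with $p=1-vv^*\neq0$. Then $p\in A$. Take $D=pAp$, so that $H=pB$. Proposition \ref{few} gives $\alpha(v^*\oplus0_n)=0$. By Lemma \ref{criterion} (i) with $\epsilon=1$, there is a left invertible operator
\[
\begin{pmatrix}v^*+R_1p&s\\R_2p&t\end{pmatrix}\colon B\oplus H^n\to B\oplus H^n.
\]
It maps $vB\oplus0$ isomorphically onto $B\oplus0$. Hence its second row restricts to a left invertible operator $pB\oplus H^n\to H^n$. So $(n+1)[p]\leq n[p]$ in $\Cu(D)$. It follows that $\ov{[p]}\leq0$, and therefore $\ov{[p]}+(n-1)\ov{[p]}\leq0$, in $\Cusim(D)$. But $p$ is the unit of $D$, and $\kappa(D)\leq n$ by Theorem \ref{bounds}. Thus $[p]\leq0$, a contradiction.
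\end{proof}

\begin{remark}
If $B$ is known to be finite, then Lemma \ref{srroom} and Theorem \ref{engine} show that (v) can be weakened. It is enough that, for some fixed $n$, every nonzero hereditary subalgebra contain a nonzero one of stable rank at most $n$.
\end{remark}

By \cite{TomsCanc}, a simple unital C*-algebra can have cancellation of finitely generated projective modules without having stable rank one. This cannot happen for countably generated Hilbert modules.

\begin{corollary}
A simple unital C*-algebra $A$ has stable rank one if and only if $M\oplus A\cong N\oplus A$ implies $M\cong N$ for all countably generated Hilbert $A$-modules $M$ and $N$.
\end{corollary}
\begin{proof}
In stable rank one, $[1]$ cancels in $\Cu(A)$, and countably generated modules with equal Cuntz classes are isomorphic \cite[Theorem 3]{CEI}. This proves necessity.

For the converse we argue as in \cite[Theorem 4.9]{RS}. Suppose that $x+[1]\leq[N]+[1]$, and let $x'\ll x$. By \eqref{rordam}, there is a module $M_0$ with $x'\leq[M_0]$ such that $M_0\oplus A$ embeds isometrically in $N\oplus A$. The image of $A$ has an orthogonal complement $M$, which is countably generated and contains the image of $M_0$. Then $M\oplus A\cong N\oplus A$, so $M\cong N$ and $x'\leq[N]$. Hence $x\leq[N]$. By A1, condition (iv) of Theorem \ref{rankone} holds.
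\end{proof}

\subsection{Arbitrary stable rank}

\begin{theorem}\label{formula}
Let $A$ be a simple unital C*-algebra and let $m\geq1$. The following are equivalent:
\begin{enumerate}[(i)]
\item
$\sr(A)\leq m$.
\item
For all $x,y\in\Cu(A)$, if $\ov x+(m-1)\ov{[1]}\leq\ov y$, then $x\leq y$.
\item
For all $x,y,z\in\Cu(A)$ with $z\neq0$, if $\ov x+\ov z+(m-1)\ov{[1]}\leq\ov y$, then $x\leq y$.
\end{enumerate}
In particular, $\sr(A)=\kappa(A)$.
\end{theorem}
\begin{proof}
(i)$\Rightarrow$(ii) is contained in Theorem \ref{bounds}, and (ii)$\Rightarrow$(iii) is clear. Assume (iii).

Let us first check that $A$ is finite. If not, there is a nonzero projection $p$ with $[p]+[1]\leq[1]$, so that $\ov{[p]}\leq0$. By simplicity, $[1]$ is dominated by a multiple of $[p]$. Hence $\ov{[1]}\leq0$, and (iii) fails for $x=z=[1]$ and $y=0$.

Next let us verify \eqref{hyp} for every $T\in A^m$. Suppose that $x'\ll x$ and
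\[
m[1]+3x\leq y+[T^*T]+x'.
\]
We may assume that $x\neq0$. Use $[T^*T]\leq[1]$, pass to $\Cusim(A)$, and subtract $\ov{[1]}$. This gives
\[
(m-1)\ov{[1]}+3\ov x\leq\ov y+\ov{x'},\qquad\ov{x'}\ll\ov x.
\]
By A2 and \eqref{wc}, $(m-1)\ov{[1]}+2\ov x\leq\ov y$. Now (iii), with $z=x$, gives $x\leq y$.

By Lemma \ref{cancelroom}, every nonzero hereditary subalgebra of $A$ has property $R(m,5)$. Theorem \ref{engine} yields (i).
\end{proof}

\begin{corollary}
Let $A_1$ and $A_2$ be simple unital C*-algebras. If there is an isomorphism of ordered semigroups $\Cu(A_1)\to\Cu(A_2)$ taking $[1]$ to $[1]$, then $\sr(A_1)=\sr(A_2)$.
\end{corollary}
\begin{proof}
By A1, $\kappa(A_1)=\kappa(A_2)$.
\end{proof}

\subsection{The radius of comparison}
Let $A$ be simple, unital, and stably finite. For a normalized 2-quasitrace $\tau$, let $d_\tau$ be the associated functional on $\Cu(A)$. The radius of comparison $\rc(A)$ of Toms \cite{TomsFlat} is the infimum of the numbers $r>0$ with the following property: if $a$ and $b$ are positive matrices over $A$ and $d_\tau([a])+r<d_\tau([b])$ for all $\tau$, then $[a]\leq[b]$.

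\begin{corollary}\label{radius}
If $A$ is simple, unital, and stably finite, then $\sr(A)\leq\lceil\rc(A)\rceil+1$.
\end{corollary}
\begin{proof}
Let $m$ be an integer with $\rc(A)\leq m-1$. We verify (iii) of Theorem \ref{formula}. Suppose that $\ov x+\ov z+(m-1)\ov{[1]}\leq\ov y$, with $z\neq0$. Every element of $\Cu(A)$ is the supremum of a $\ll$-increasing sequence of classes of positive matrices over $A$. Let $x'\ll x$ and $0\neq z'\ll z$ be such classes. By A1, applied to slightly larger approximants, there are a class $y'\leq y$ of the same kind and $n\in\N$ such that
\[
x'+z'+(m-1+n)[1]\leq y'+n[1].
\]
By simplicity, $[1]\leq kz'$ for some $k$. Therefore
\[
d_\tau(x')+m-1+\frac1k\leq d_\tau(y')
\]
for all $\tau$. Since $\rc(A)<m-1+1/k$, we get $x'\leq y'\leq y$. Taking the supremum over $x'$ gives $x\leq y$.
\end{proof}

\begin{remark}
The interest of Corollary \ref{radius} is in the range $\rc(A)>0$; for algebras with strict comparison see \cite{FuLin, Lin, Thiel}. The corollary shows that a simple unital stably finite C*-algebra with finite radius of comparison has finite stable rank. By \cite[Corollary 4.10]{RS}, the two versions of $\Cusim(A)$ defined in \cite{RobertNCCW} and \cite{RS} therefore coincide for all such algebras.
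\end{remark}

\begin{thebibliography}{RW10}

\bibitem[APT18]{APT}
R. Antoine, F. Perera, and H. Thiel, \emph{Tensor products and regularity properties of Cuntz semigroups}, Mem. Amer. Math. Soc. \textbf{251} (2018).

\bibitem[Bla83]{Blackadar}
B. Blackadar, \emph{A stable cancellation theorem for simple C*-algebras}, Proc. London Math. Soc. (3) \textbf{47} (1983), 303--305.

\bibitem[CEI08]{CEI}
K. T. Coward, G. A. Elliott, and C. Ivanescu, \emph{The Cuntz semigroup as an invariant for C*-algebras}, J. Reine Angew. Math. \textbf{623} (2008), 161--193.

\bibitem[Fu25]{Fu}
X. Fu, \emph{From stable rank one to real rank zero: a note on tracial approximate oscillation zero}, arXiv:2512.23911.

\bibitem[FLL22]{FLL}
X. Fu, K. Li, and H. Lin, \emph{Tracial approximate divisibility and stable rank one}, J. London Math. Soc. (2) \textbf{106} (2022).

\bibitem[FL25]{FuLin}
X. Fu and H. Lin, \emph{Tracial oscillation zero and stable rank one}, Canad. J. Math. \textbf{77} (2025).

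\bibitem[HV84]{HV}
R. H. Herman and L. N. Vaserstein, \emph{The stable range of C*-algebras}, Invent. Math. \textbf{77} (1984), 553--555.

\bibitem[Lin25]{Lin}
H. Lin, \emph{Strict comparison and stable rank one}, J. Funct. Anal. \textbf{289} (2025).

\bibitem[Rie83a]{Rieffel}
M. A. Rieffel, \emph{Dimension and stable rank in the K-theory of C*-algebras}, Proc. London Math. Soc. (3) \textbf{46} (1983), 301--333.

\bibitem[Rie83b]{RieffelCanc}
M. A. Rieffel, \emph{The cancellation theorem for projective modules over irrational rotation C*-algebras}, Proc. London Math. Soc. (3) \textbf{47} (1983), 285--302.

\bibitem[Rob12]{RobertNCCW}
L. Robert, \emph{Classification of inductive limits of 1-dimensional NCCW complexes}, Adv. Math. \textbf{231} (2012), 2802--2836.

\bibitem[Rob13]{RobertDim}
L. Robert, \emph{The Cuntz semigroup of some spaces of dimension at most two}, C. R. Math. Acad. Sci. Soc. R. Can. \textbf{35} (2013), 22--32.

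\bibitem[Rob16]{RobertZ}
L. Robert, \emph{Remarks on $\mathcal Z$-stable projectionless C*-algebras}, Glasg. Math. J. \textbf{58} (2016), 273--277.

\bibitem[RS19]{RS}
L. Robert and L. Santiago, \emph{A revised augmented Cuntz semigroup}, arXiv preprint, April 2019. Results are numbered as in this version.

\bibitem[R{\o}r91]{RordamUHF}
M. R{\o}rdam, \emph{On the structure of simple C*-algebras tensored with a UHF-algebra}, J. Funct. Anal. \textbf{100} (1991), 1--17.

\bibitem[RW10]{RW}
M. R{\o}rdam and W. Winter, \emph{The Jiang--Su algebra revisited}, J. Reine Angew. Math. \textbf{642} (2010), 129--155.

\bibitem[Thi26]{Thiel}
H. Thiel, \emph{Ranks of operators and pureness of C*-algebras}, arXiv:2610.06761.

\bibitem[Tom06a]{TomsCanc}
A. S. Toms, \emph{Cancellation does not imply stable rank one}, Bull. London Math. Soc. \textbf{38} (2006), 1005--1008.

\bibitem[Tom06b]{TomsFlat}
A. S. Toms, \emph{Flat dimension growth for C*-algebras}, J. Funct. Anal. \textbf{238} (2006), 678--708.

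\bibitem[Vil99]{Villadsen}
J. Villadsen, \emph{On the stable rank of simple C*-algebras}, J. Amer. Math. Soc. \textbf{12} (1999), 1091--1102.

\end{thebibliography}

\end{document}
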